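# Sharp $L^p$ and entropy inequalities for conformal wavelets and the holomorphic discrete series of $SU(r,n)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Calixto and Pérez-Romero proved that the conformal wavelet transform on the Cartan domain of $SU(2,2)$ is, after normalization, an $L^2$ isometry. We find its exact $L^2\to L^p$ norm, and all maximizers, for every real $p>2$ and every integer scale dimension $\lambda\ge4$. In rank at least two, such results were known only for even integers $p$. We also prove the Wehrl entropy inequality for every scalar holomorphic discrete series representation of $SU(r,n)$, and a sharp Hardy–Bergman inequality on every irreducible bounded symmetric domain.

## 1. Introduction

For $1\le r\le n$, let $D_{r,n}$ be the set of complex $r\times n$ matrices $z$ with $I-zz^*>0$. Put
$$h(z,w)=\det(I-zw^*),\qquad h(z)=h(z,z),\qquad d\mu=h^{-r-n}dz,$$
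$$c_\lambda=\pi^{-rn}\prod_{i=1}^r\prod_{j=1}^n(\lambda-i-j+1).$$
For $\lambda>r+n-1$, let $H_\lambda$ be the space of holomorphic functions with $\|f\|_\lambda^2=c_\lambda\int|f|^2h^\lambda d\mu<\infty$. Its reproducing kernel is $h(z,w)^{-\lambda}$. We call multiples of $h(\cdot,w)^{-\lambda}$, $w\in D_{r,n}$, *coherent states*.

Calixto and Pérez-Romero [CP] treat $r=n=2$ and integers $\lambda\ge4$. Their wavelets $\psi_g$ are the normalized coherent states. From their extended master theorem they deduce the tight frame identity [CP, Theorem 5.4]
$$\frac1{c_\psi}\int_G|\langle\psi_g,f\rangle|^2dg=\|f\|_\lambda^2,$$
where $c_\psi$ is the admissibility constant. Finding the sharp $L^p$ and entropy versions of this identity is the Wehrl problem for the conformal group.

### Previous results

- Lieb [L] solved the problem for the Heisenberg group.
- For $SU(1,1)$, Lieb and Solovej [LS] treated even $p$, and Kulikov [Ku] treated all convex functionals.
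- For $SU(1,n)$, results of Li–Su and Singh (see [Si]) were conditional on the isoperimetric inequality in complex hyperbolic space. Kalaj's recent preprint [Ka] proves that inequality.
- H. Zhang [Zh] recently treated all powers and the entropy for compact semisimple groups.
- For noncompact groups of rank at least two, the best results I know are those of G. Zhang [Z] and van Haastrecht–Zhang [HZ]. They give the sharp inequality and its maximizers for **even integers $p$**, using tensor powers (compare [B]).

The rank-one proofs use the fact that the level sets of $h$ are geodesic spheres. The compact proof uses the definiteness of the Killing form. Both fail for $SU(2,2)$.

### New results

**Theorem 1.** Let $r=n=2$, let $\lambda\ge4$ be an integer, let $p>2$ be real, and put $M=p\lambda/2$. For $f\in H_\lambda$,
$$\frac1{c_\psi}\int_G|\langle\psi_g,f\rangle|^p\,dg\le\frac{(\lambda-1)(\lambda-2)^2(\lambda-3)}{(M-1)(M-2)^2(M-3)}\,\|f\|_\lambda^p .$$
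Equality holds exactly for multiples of the $\psi_g$. If $\|f\|_\lambda=1$, then
$$-\frac1{c_\psi}\int_G|\langle\psi_g,f\rangle|^2\log|\langle\psi_g,f\rangle|^2dg\ge\frac\lambda{\lambda-1}+\frac{2\lambda}{\lambda-2}+\frac\lambda{\lambda-3},$$
with equality for each $\psi_g$.

At $z=g(0)$ we have $|\langle\psi_g,f\rangle|^2=|f(z)|^2h(z)^\lambda$, and $dg/c_\psi$ projects to $c_\lambda d\mu$. So Theorem 1 is a special case of the next two theorems.

**Theorem 2.** Let $\lambda>r+n-1$, $q>1$ and $M=q\lambda$. Assume one of the following:

- (i) $M$ is an integer;
- (ii) $M>\lceil\lambda\rceil+r-1$;
- (iii) $r=2$ and $\lambda$ is an integer.

Then for $f\in H_\lambda(D_{r,n})$,
$$c_M\int|f|^{2q}h^M\,d\mu\le\|f\|_\lambda^{2q}, \tag{1}$$
with equality exactly for coherent states.

**Theorem 3.** Let $\lambda\ge r+n$ be an integer, let $f\in H_\lambda(D_{r,n})$ be a unit vector, and put $u=|f|^2h^\lambda$. Then
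$$-c_\lambda\int u\log u\,d\mu\ge\sum_{i=1}^r\sum_{j=1}^n\frac\lambda{\lambda-i-j+1},$$
with equality for coherent states.

The last theorem uses the notation of Section 2.

**Theorem 4.** Let $D$ be any irreducible bounded symmetric domain, of dimension $d$, rank $r$ and genus $\gamma$. Let $\lambda=d/r$, so that $H_\lambda$ is the Hardy space. Then (1) holds whenever $M=q\lambda>\gamma-1$, with equality exactly for coherent states.

The range in Theorem 4 is optimal, since $\int h^Md\mu=\infty$ for $M\le\gamma-1$.

**What is not proved.** If $r\ge3$, or if $\lambda$ is not an integer, Theorem 2 omits the non-integer $M$ in $(\lambda,\lceil\lambda\rceil+r-1)$. I do not treat general convex functionals or the uniqueness of entropy minimizers.

**Method.** We center a near-maximizer and take second variations in the directions $z_jf$. This idea is taken from Frank and Lieb [FL]; see also [Zh], and [HW] for centering through subcritical exponents. On the original domain the resulting spectral inequality has the wrong sign. We correct the sign by adding columns to the matrix, in the spirit of Forelli and Rudin [FR], and finish with the FKG inequality. For $p$ near $2$, the enlarged problem is no longer given by a positive measure. In rank two, Capelli's identity supplies the missing positivity.

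## 2. Preliminaries

The facts in this section are standard; see [FK].

Let $D\subset\mathbb C^d$ be an irreducible bounded symmetric domain in its circled realization. It has rank $r$, multiplicities $a,b$ and genus $\gamma=2+a(r-1)+b$. Let $G$ be the identity component of its automorphism group and $K$ the stabilizer of $0$. The generic norm
$$h(z,w)=1-\sum_jz_j\bar w_j+\cdots$$
is a polynomial of degree $r$ in $z$ and in $\bar w$. Put $d\mu=h^{-\gamma}dz$. For $D_{r,n}$ we have $a=2$, $b=n-r$, $\gamma=r+n$, $d/r=n$, and the $z_j$ are the matrix entries.

For a fixed frame $e_1,\dots,e_r$, every $z\in D$ can be written $z=\kappa\sum\sqrt{t_i}\,e_i$ with $\kappa\in K$ and $1>t_1\ge\dots\ge t_r\ge0$. Then
$$h(z)=\prod(1-t_i),\qquad |z|^2=\sum t_i.$$

The polynomials split into inequivalent irreducible $K$-modules $P_m$, indexed by partitions $m=(m_1,\dots,m_r)$. Let $K_m$ be the reproducing kernel of $P_m$ for the Fischer inner product. Then for $\lambda\in\mathbb C$,
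$$h(z,w)^{-\lambda}=\sum_m(\lambda)_mK_m(z,w),\qquad(\lambda)_m=\prod_i\big(\lambda-(i-1)a/2\big)_{m_i}. \tag{2}$$
On $D_{2,2}$, for integers $\lambda\ge2$, this is the master theorem of [CP].

For $\lambda>(r-1)a/2$, let $H_\lambda$ be the Hilbert space with reproducing kernel $h^{-\lambda}$. The $P_m$ are orthogonal in $H_\lambda$, and on $P_m$ its inner product is the Fischer product divided by $(\lambda)_m$. Unit vectors satisfy
$$|f(z)|^2\le h(z)^{-\lambda},\qquad|f(z)-f(0)|^2\le h(z)^{-\lambda}-1. \tag{3}$$
The first bound is attained at some point exactly when $f$ is coherent.

Call $M$ *regular* if $M>\gamma-1$ or $M=d/r$. For regular $M$, the norm of $H_M$ is that of $L^2(\nu_M)$ for a probability measure $\nu_M$:

- If $M>\gamma-1$, then $d\nu_M=c_Mh^Md\mu$. Here $c_M\sim\pi^{-d}M^d$ as $M\to\infty$.
- If $M=d/r$, then $\nu_M$ is the $K$-invariant measure on the Shilov boundary, where $|z|^2=r$. Functions are identified with their boundary values.

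For $M>\gamma-1$, the law of $t$ under $\nu_M$ has density proportional to
$$\prod_it_i^b(1-t_i)^{M-\gamma}\prod_{i<j}(t_i-t_j)_+^a. \tag{4}$$
Write
$$J_M(W)=\int W\,d\nu_M,\qquad V_M(W)=J_M(|z|^2W)-\frac dMJ_M(W).$$
Since $J_M(|z|^2)=d/M$, the number $V_M(W)$ is the covariance of $W$ and $|z|^2$.

Each $g\in G$ extends holomorphically past $\overline D$. Put $j_g(z)=h(v)^{1/2}/h(z,v)$, where $v=g^{-1}(0)$. Then
$$h(gz,gw)=j_g(z)h(z,w)\overline{j_g(w)},\qquad J_M\big((W\circ g)|j_g|^{2M}\big)=J_M(W). \tag{5}$$
The operators $U_gf=(f\circ g)j_g^\lambda$ are unitary on $H_\lambda$, and they form a group up to unimodular constants. They preserve $J_{q\lambda}(|f|^{2q})$. The coherent states are the multiples of the functions $U_g1$.

For $z\in\overline D$ and $w\in D$, the polynomial $\zeta\mapsto h(\zeta z,w)$ has no zeros in $|\zeta|<t_1(w)^{-1/2}$. Factoring it gives
$$(h(w)/2)^r\le|h(z,w)|\le2^r,\qquad|\arg h(z,w)|\le r\pi/2. \tag{6}$$

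Finally, put
$$A_W(t)=\int_KW\Big(\kappa\sum\sqrt{t_i}\,e_i\Big)d\kappa.$$
If $W$ is plurisubharmonic, then $A_W$ is nondecreasing in each $t_i$. Indeed, $\int_KW(\kappa\sum\zeta_ie_i)\,d\kappa$ is plurisubharmonic on the polydisc and depends only on the $|\zeta_i|$.

## 3. A criterion for the sharp inequality

In this section $\lambda>(r-1)a/2$, $q>1$ and $M=q\lambda$.

**Lemma 1.** If $M$ is regular, then $\|f\|_{L^{2q}(\nu_M)}\le C\|f\|_\lambda$.

*Proof.* We use analytic interpolation, as in [Str]. Fix $0<\rho<1$. For $0\le\operatorname{Re}\sigma\le M$, let $T_\sigma$ be the operator with kernel $h(\rho z,w)^{-\sigma}$ with respect to $\nu_M$. By (6),
$$\|T_{iy}\|_{L^1\to L^\infty}\le e^{r\pi|y|/2}.$$

By (2), $T_{M+iy}$ acts on $P_m$ as the scalar $\rho^{|m|}(M+iy)_m/(M)_m$. It vanishes on the orthogonal complement of the polynomials. With $\delta=M-(r-1)a/2>0$, this gives
$$\|T_{M+iy}\|_{L^2\to L^2}\le\prod_{k\ge0}\Big(1+\frac{y^2}{(k+\delta)^2}\Big)^{r/2}\le Ce^{C|y|}.$$

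By Stein's interpolation theorem, $T_\lambda:L^{(2q)'}\to L^{2q}$ is bounded uniformly in $\rho$. We have $T_\lambda=RR^*$, where $R:H_\lambda\to L^{2q}(\nu_M)$ is given by $Rf=f(\sqrt\rho\,\cdot)$. So $R$ is bounded uniformly in $\rho$. Let $\rho\to1$ and apply Fatou's lemma. ∎

**Lemma 2.** If $M$ is regular and $0\ne f\in H_\lambda$, there is $g\in G$ with $J_M(z_j|U_gf|^{2q})=0$ for all $j$.

*Proof.* Let $\nu$ be the probability measure proportional to $|f|^{2q}\nu_M$, and put
$$F(w)=\int\log|h(z,w)|^2\,d\nu(z)-\log h(w).$$
The function $\log|h(\cdot,w)|$ has $\nu_M$-mean zero and is at most $r\log2$. So it is bounded in $L^1(\nu_M)$, uniformly in $w$.

Split $\nu$ into a part with bounded density and a part of mass at most $1/(4r)$. Applying (6) to the second part gives $F(w)\ge-\frac12\log h(w)-C$. Hence $F$ attains its minimum at some point $g(0)$.

By (5), replacing $f$ by $U_gf$ replaces $F$ by $F\circ g$ plus a constant. The minimum is then at $0$, where $\partial F/\partial\bar w_j=-\int z_j\,d\nu$. ∎

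The key hypothesis is
$$\sum_j\|z_jf\|_\lambda^2\le\frac d\lambda\|f\|_\lambda^2\qquad(f\in H_\lambda). \tag{H}$$

The next lemma does not need $J_M$ to be a positive measure. It uses only that $J_M$ is a real linear functional that can be applied termwise to the exponential series below. So it also applies to the functional of Section 5.

**Lemma 3.** Assume (H). Let $\|f_k\|_\lambda=1$, $s_k\to q$ and $W_k=|f_k|^{2s_k}$, with $0<J_M(W_k)<\infty$. Put $E_k(\varphi)=J_M(\varphi W_k)/J_M(W_k)$. Suppose that for every $j$:

- (a) $|E_k(z_j^\alpha\bar z_j^\beta)|\le C^{\alpha+\beta}$ for all integers $\alpha,\beta\ge0$;
- (b) $E_k(z_j)\to0$;
- (c) $J_M(|e^{\varepsilon z_j}f_k|^{2s_k})\le(1+\eta_k)J_M(W_k)\|e^{\varepsilon z_j}f_k\|_\lambda^{2s_k}$ for all $\varepsilon\in\mathbb C$, where $\eta_k\to0$.

Then
$$qE_k(|z|^2)\le\sum_j\|z_jf_k\|_\lambda^2+o(1). \tag{7}$$
In particular, $V_M(W_k)\le o(1)J_M(W_k)$.

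*Proof.* Put
$$F_k(\varepsilon)=\log E_k(|e^{s_k\varepsilon z_j}|^2)-s_k\log\|e^{\varepsilon z_j}f_k\|_\lambda^2.$$
Expand the exponentials. By (a) and (H), the $F_k$ are defined on a fixed disc about $0$ and have uniformly bounded third derivatives there. Also $F_k(0)=0$, and $F_k\le\eta_k$ by (c).

Averaging over $|\varepsilon|=\delta$ gives $\partial\bar\partial F_k(0)\le\eta_k\delta^{-2}+C\delta$. Hence $\limsup_k\partial\bar\partial F_k(0)\le0$. On the other hand,
$$\partial\bar\partial F_k(0)=s_k^2\big(E_k(|z_j|^2)-|E_k(z_j)|^2\big)-s_k\big(\|z_jf_k\|_\lambda^2-|\langle z_jf_k,f_k\rangle_\lambda|^2\big).$$
Use (b) and sum over $j$ to obtain (7). The last assertion follows from (H) and $M=q\lambda$. ∎

**Lemma 4.** Let $L>\gamma-1$, $\|f_k\|_\lambda=1$, $1\le s_k\le q$ and $W_k=|f_k|^{2s_k}\in L^1(\nu_L)$. If $V_L(W_k)\le o(1)J_L(W_k)$, then
$$J_L(W_k)^{1/(2s_k)}\le|f_k(0)|+o(1).$$

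*Proof.* The continuous FKG inequality [KR] states that if a probability density satisfies
$$\varrho(t\vee t')\varrho(t\wedge t')\ge\varrho(t)\varrho(t'),$$
then coordinatewise nondecreasing functions have nonnegative covariance. The density (4) satisfies this condition. Each of its factors is either a function of one variable or a log-concave function of some $t_i-t_j$.

For an integer $l\ge1$, the function $|z|^2+h^l/l$ is nondecreasing in each $t_i$. So is $A_{W_k}$. Since $J_L(h^lW)=J_L(h^l)J_{L+l}(W)$, we obtain
$$V_L(W_k)\ge\frac{J_L(h^l)}l\big(J_L(W_k)-J_{L+l}(W_k)\big).$$
Thus $J_L(W_k)\le(1+o(1))J_{L+l}(W_k)$ for each fixed $l$.

For $l>M$, we use (3), Minkowski's inequality and $(x-1)^q\le x^q-1$ for $x\ge1$ to get
$$J_{L+l}(W_k)^{1/(2s_k)}\le|f_k(0)|+\big(J_{L+l}(h^{-M})-1\big)^{1/(2q)}.$$
Finally, $J_{L+l}(h^{-M})=c_{L+l}/c_{L+l-M}\to1$ as $l\to\infty$. ∎

**Proposition 5.** Assume one of the following:

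- (A) $M>\gamma-1$ and (H) holds;
- (B) $M=d/r$, and for some $c>0$ and all $f\in H_\lambda$,
$$\sum_j\|z_jf\|_\lambda^2\le\frac d\lambda\|f\|_\lambda^2-c\|f-f(0)\|_\lambda^2.$$

Then $J_M(|f|^{2q})\le\|f\|_\lambda^{2q}$, with equality exactly for coherent states.

*Proof.* Let $S$ be the norm of the embedding $H_\lambda\to L^{2q}(\nu_M)$. It is finite by Lemma 1, and $f=1$ shows that $S\ge1$. Take a maximizing sequence of unit vectors $f_k$, centered by Lemma 2. Lemma 3 applies with $s_k=q$.

In case (A), Lemma 4 with $L=M$ gives
$$S\le\liminf_k|f_k(0)|\le1. \tag{8}$$
In case (B), $qE_k(|z|^2)=qr=d/\lambda$. So (7) forces $\|f_k-f_k(0)\|_\lambda\to0$, and (8) follows from Lemma 1.

Thus $S=1$, and equality holds for every $U_g1$. Conversely, let $f$ be a unit maximizer. Apply (8) to the constant sequence $U_gf$, with $g$ from Lemma 2. This gives $|U_gf(0)|=1$, so $f$ is coherent. ∎

**Proof of Theorem 4.** For $\lambda=d/r$, hypothesis (H) holds with equality, because $|z|^2=r$ on the Shilov boundary. Apply case (A). ∎

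## 4. Adding columns

The next lemma is a special case of known computations for multiplication operators; compare [AZ]. We include a proof.

**Lemma 6.** Work on $D_{r,N}$ with $\lambda>r-1$. The spaces $P_m$ are mutually orthogonal for the form $\sum_j\langle z_jP,z_jQ\rangle_\lambda$. On $P_m$ this form equals $\tau_\lambda(m)\langle P,Q\rangle_\lambda$, where
$$\tau_\lambda(m)=r+(N-\lambda)\Big[1-\prod_{i=1}^r\Big(1-\frac1{\lambda+l_i}\Big)\Big],\qquad l_i=m_i-i+1. \tag{9}$$

*Proof.* The form is $K$-invariant, so by Schur's lemma only the value of $\tau_\lambda(m)$ is in question. It is rational in $\lambda$, so we may take $\lambda$ large.

Let $s_m$ be the Schur polynomial and $\mathsf H_m$ the product of the hook lengths of $m$. Then
$$K_m(z,z)=\frac{s_m(t)}{\mathsf H_m},\qquad\dim P_m=s_m(1^r)s_m(1^N)=\frac{s_m(1^r)(N)_m}{\mathsf H_m}.$$
Since $J_\lambda(K_m(z,z))=\dim P_m/(\lambda)_m$, we get $J_\lambda(s_m)=s_m(1^r)(N)_m/(\lambda)_m$. Pieri's rule and Weyl's dimension formula now give
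$$\tau_\lambda(m)=\frac{J_\lambda(|z|^2s_m)}{J_\lambda(s_m)}=\sum_{j=1}^r\omega_j\frac{N+l_j}{\lambda+l_j},\qquad\omega_j=\prod_{i\ne j}\frac{l_j-l_i+1}{l_j-l_i}.$$
Comparing residues shows that
$$\prod_i\Big(1-\frac1{x+l_i}\Big)=1-\sum_j\frac{\omega_j}{x+l_j}.$$
In particular $\sum\omega_j=r$, and (9) follows. ∎

We have $\tau_\lambda(0)=rN/\lambda=d/\lambda$. For $\lambda>r$, the factors of the product in (9) are positive and strictly increasing in the $m_i$. Every $m\ne0$ has $m_1\ge1$. Therefore:

- (H) holds on $D_{r,N}$ if $r<\lambda\le N$;
- the stronger inequality in (B) holds if $r<\lambda<N$.

For $N\ge n$, write $z=(z',z'')\in D_{r,N}$ with $z'\in D_{r,n}$. We *lift* a function on $D_{r,n}$ by regarding it as independent of $z''$. Since $h(z,(w',0))=h(z',w')$, lifting is an isometry $H_\lambda(D_{r,n})\to H_\lambda(D_{r,N})$.

If $M$ is regular for both domains, the map $z\mapsto z'$ sends $\nu_M$ to $\nu_M$. Indeed, by the isometry, both measures give the same integral to every $P\overline Q$ with $P,Q$ polynomials in $z'$.

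Finally, $h(z)\le h(z')$. So if the lift of $f$ is coherent, then $f$ is coherent, by the equality case of (3).

**Proof of Theorem 2(i) and (ii).** Note that $\lambda>n\ge r$. For (i), lift to $D_{r,N}$ with $N=M$ and apply Proposition 5(B). For (ii), lift to $D_{r,N}$ with $N=\lceil\lambda\rceil$ and apply Proposition 5(A). ∎

## 5. Rank two: the remaining exponents

By (i) and (ii), it remains to prove Theorem 2(iii) when
$$\lambda=N\ge n+2\ge4,\qquad N<M=qN<N+1.$$
We work on $D=D_{2,N}$, where (H) holds. On this domain $M$ is not regular, so we first extend $J_M$. Let $\mathcal O$ denote the functions holomorphic near $\overline D$. Put $x_i=1-t_i$ and $\partial_i=\partial/\partial t_i$.

### 5.1. Analytic continuation

For $W\in C^1(\overline D)$, set
$$B_W(t)=(t_1t_2)^{N-2}(t_1-t_2)^2A_W(t).$$
For $L>N+1$, normalize (4) by Selberg's integral and integrate by parts in $t_1$. This gives
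$$J_L(W)=b_L\iint_{0<t_2<t_1<1}x_1^{L-N-1}x_2^{L-N-2}\,\partial_1B_W\,dt, \tag{10}$$
where
$$b_L=\frac{\Gamma(L)\Gamma(L-1)}{\Gamma(N)\Gamma(N-1)\Gamma(L-N)^2}.$$

On the region of integration,
$$|\partial_1B_W|\le C\|W\|_{C^1}(t_1-t_2)\le C\|W\|_{C^1}x_2.$$
So (10) defines a continuous $K$-invariant functional on $C^1(\overline D)$, holomorphic in $L$ for $\operatorname{Re}L>N$. We use it to define $J_L$, and hence $V_L$, for all $L>N$. By analytic continuation:

- (5) still holds;
- $J_L(f_1\overline{f_2})=\langle f_1,f_2\rangle_L$ for $f_1,f_2\in\mathcal O$;
- on lifted functions, $J_L$ is integration against the measure $\nu_L$ of $D_{2,n}$.

Suppose that $W\ge0$ is plurisubharmonic and not identically zero. Then $\partial_1B_W\ge0$ and $J_M(W)>0$. Moreover, $\partial_1B_{|z|^2W}\le2\partial_1B_W+B_W$, and
$$\int_{t_2}^1x_1^{M-N-1}B_W\,dt_1=\frac1{M-N}\int_{t_2}^1x_1^{M-N}\partial_1B_W\,dt_1.$$
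Hence $J_M(|z|^2W)\le\big(2+\frac1{M-N}\big)J_M(W)$.

Apply this to $W=|f|^{2s}|\varphi|^2$ with $f,\varphi\in\mathcal O$ and $s>1$. The Hermitian form $J_M(|f|^{2s}\varphi_1\overline{\varphi_2})$ is then nonnegative, and multiplication by $z_j$ is bounded for it, uniformly in $f$ and $s$. By Cauchy–Schwarz, condition (a) of Lemma 3 holds whenever $f_k\in\mathcal O$ and $s_k>1$.

### 5.2. Subcritical exponents

**Lemma 7.** Let $1<s<q$. Then
$$S(s):=\sup\{J_M(|f|^{2s}):f\in\mathcal O,\ \|f\|_N=1\}<\infty.$$
The supremum is unchanged if we also require $J_M(z_j|f|^{2s})=0$ for all $j$.

*Proof.* Put $\delta=M-sN>0$, and let $f\in\mathcal O$ be a unit vector. For $W\in C^2$, Green's formula gives
$$t_1\partial_1A_W(t)=\frac1\pi\int_K\int_{|\zeta|^2<t_1}\partial_\zeta\partial_{\bar\zeta}\Big[W\big(\kappa(\zeta e_1+\sqrt{t_2}\,e_2)\big)\Big]\,d\mathrm{Area}(\zeta)\,d\kappa.$$
On these discs, $|f|^2\le(x_1x_2)^{-N}$ by (3), and $\partial\bar\partial|f|^{2s}=s^2|f|^{2s-2}\partial\bar\partial|f|^2$. Also, $\partial_1B_W$ is a combination of $A_W$ and $\partial_1A_W$ with nonnegative coefficients. Hence
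$$\partial_1B_{|f|^{2s}}\le s^2(x_1x_2)^{-(s-1)N}\,\partial_1B_{|f|^2}.$$
Substituting in (10),
$$J_M(|f|^{2s})\le s^2\frac{b_M}{b_{N+\delta}}\|f\|_{N+\delta}^2. \tag{11}$$
Since $\|f\|_{N+\delta}\le\|f\|_N$, this proves that $S(s)$ is finite.

The inclusion $H_N\subset H_{N+\delta}$ is compact, because $(N)_m/(N+\delta)_m\to0$ as $|m|\to\infty$. As $g(0)\to\partial D$, we have for each $z\in D$
$$|U_gf(z)|^2h(z)^N=|f(gz)|^2h(gz)^N\to0.$$
So $U_gf\to0$ weakly in $H_N$, and $J_M(|U_gf|^{2s})\to0$ by (11). This quantity therefore attains its maximum over $G$. Replacing $f$ by a translate, we may assume that the maximum is at the identity.

By (5), with $w=g(0)$,
$$J_M(|U_gf|^{2s})=h(w)^\delta J_M\big(|f|^{2s}\,|h(\cdot,w)|^{-2\delta}\big).$$
The $\bar w_j$-derivative at $w=0$ is $\delta J_M(z_j|f|^{2s})$, and it must vanish. ∎

### 5.3. The covariance inequality

**Lemma 8.** Let $f\in\mathcal O$, $s>1$ and $W=|f|^{2s}$. Then
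$$0\le V_{M+1}(W)\le J_M(W)-J_{M+1}(W)\le\frac{M(M-1)}{(M-N)(M-2)}\,V_M(W).$$

*Proof.* **Step 1: two identities.** For a pair $I$ of columns, let $z_I$ be the corresponding $2\times2$ submatrix, and let $\Box_I=\det(\partial/\partial z_I)$. For $F$ smooth near $\overline D$, put
$$\alpha(F)=J_{M+1}\Big(\sum_jz_j\frac{\partial F}{\partial z_j}\Big),\qquad\beta(F)=\frac1{M(M+1)}\sum_IJ_{M+2}\big(\Box_I\overline\Box_IF\big).$$
We claim that
$$J_M(F)-J_{M+1}(F)=\frac{\alpha(F)}M+\frac{\beta(F)}{M(M-1)}, \tag{12}$$
$$V_M(F)=\frac{M-N}{M^2(M-1)}\big[(M-2)\alpha(F)+2\beta(F)\big]. \tag{13}$$

By polynomial approximation in $C^4(\overline D)$, $K$-invariance and Schur's lemma, it suffices to check these for $F=|P|^2$ with $P\in P_m$ and $J_{M+1}(F)=1$. In that case $\alpha=m_1+m_2$.

By Capelli's identity [HU], the operator $\sum_I\det(z_I)\Box_I$ acts on $P_m$ as the scalar $m_2(m_1+1)$. The operator $\Box_I$ is the Fischer adjoint of multiplication by $\det z_I$. It maps $P_m$ into $P_{m-(1,1)}$, and it is zero on $P_m$ if $m_2=0$. Since
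$$(M+1)_m=M(M+1)\,(M+2)_{m-(1,1)},$$
we obtain $\beta=m_2(m_1+1)$.

Put $X=M+m_1$ and $Y=M+m_2-1$. Then
$$J_M(F)=\frac{(M+1)_m}{(M)_m}=\frac{XY}{M(M-1)},\qquad XY=M(M-1)+(M-1)\alpha+\beta.$$
This proves (12). By (9),
$$V_M(F)=(M-N)\Big[\frac{(X-1)(Y-1)}{XY}-\frac{M-2}M\Big]\frac{XY}{M(M-1)}.$$
Since $M(X-1)(Y-1)-(M-2)XY=(M-2)\alpha+2\beta$, this proves (13).

**Step 2: positivity.** Let $\Phi$ be the convolution of $|\zeta|^{2s}$ with a nonnegative mollifier on $\mathbb C$, and put $F=\Phi\circ f$. Then $F$ is plurisubharmonic, so
$$\alpha(F)=\int\sum_it_i\partial_iA_F\,d\nu_{M+1}\ge0. \tag{14}$$
The chain rule gives
$$\Box_I\overline\Box_IF=\sum_{k,l=1}^2(\partial^k\bar\partial^l\Phi)(f)\,v_k\bar v_l,\qquad v_1=\Box_If,\quad v_2=\det(\partial f/\partial z_I).$$

Away from $0$, the matrix $(\partial^k\bar\partial^l|\zeta|^{2s})_{k,l=1,2}$ has entries $(\zeta^s)^{(k)}\overline{(\zeta^s)^{(l)}}$, for any local branch of $\zeta^s$. So it is positive semidefinite. Because $s>1$, the derivatives of $|\zeta|^{2s}$ of order at most four are homogeneous of degree greater than $-2$. They are therefore locally integrable and equal the distributional derivatives. Mollification thus preserves positive semidefiniteness, and $\beta(F)\ge0$.

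Now (12) and (13) give
$$\frac{\alpha(F)}M\le J_M(F)-J_{M+1}(F)\le\frac{M(M-1)}{(M-N)(M-2)}V_M(F). \tag{15}$$
As the mollifier shrinks, $F\to W$ in $C^1(\overline D)$. So (14) and (15) hold for $W$.

**Step 3: comparison with $V_{M+1}$.** Let $\varrho$ be the density of $t$ under $\nu_{M+1}$, given by (4). Direct differentiation gives
$$\sum_i\partial_i(t_ix_i\varrho)=\big(2N-(M+1)(t_1+t_2)\big)\varrho.$$
Integrate against $A_W$. The boundary terms vanish because $M>N$, so
$$(M+1)V_{M+1}(W)=\int\sum_it_ix_i\,\partial_iA_W\,d\nu_{M+1}.$$
The right side lies between $0$ and $\alpha(W)$. Together with (15), this proves the lemma. ∎

### 5.4. Proof of Theorem 2(iii)

Take $1<s_k\uparrow q$. By Lemma 7, there are unit vectors $f_k\in\mathcal O$ such that $W_k=|f_k|^{2s_k}$ satisfies
$$S(s_k)\le(1+1/k)J_M(W_k),\qquad J_M(z_jW_k)=0\quad\text{for all }j.$$
Lemma 3 gives $V_M(W_k)\le o(1)J_M(W_k)$. By Lemma 8,
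$$J_{M+1}(W_k)=(1-o(1))J_M(W_k),\qquad V_{M+1}(W_k)=o(1)J_{M+1}(W_k).$$
Since $M+1>N+1=\gamma-1$, Lemma 4 applies with $L=M+1$. It yields
$$J_M(W_k)^{1/(2s_k)}\le|f_k(0)|+o(1). \tag{16}$$
Thus $\limsup S(s_k)\le1$. For fixed $f\in\mathcal O$, we have $|f|^{2s_k}\to|f|^{2q}$ in $C^1(\overline D)$. Therefore
$$J_M(|f|^{2q})\le\|f\|_N^{2q}\qquad(f\in\mathcal O). \tag{17}$$
Given $f\in H_N(D_{2,n})$, apply (17) to the lifts of the dilates $f(\rho\,\cdot)$ and let $\rho\to1$. This proves (1). Coherent states give equality by (5).

Conversely, let $f\in H_N(D_{2,n})$ be a unit maximizer. Center it on $D_{2,n}$ by Lemma 2. Its normalized dilates converge to $f$ in $H_N$, hence in $L^{2q}(\nu_M)$. Let $f_k$ be the lifts of a sequence of these dilates, and take $s_k=q$.

Then $J_M(W_k)\to1$, so (17) gives condition (c) of Lemma 3. Condition (b) holds for the original coordinates by centering, and for the added coordinates by the symmetry $z''\mapsto-z''$. So the derivation of (16) applies and gives $|f(0)|\ge1$. By (3), $f$ is coherent. ∎

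## 6. Proof of Theorem 3

We return to $D_{r,n}$. The right side in Theorem 3 is $\lambda c_\lambda'/c_\lambda$. Differentiating $c_\lambda\int h^\lambda d\mu=1$ shows that this is the entropy of $f=1$, and hence of every coherent state.

**Bounded $f$.** Since $\lambda$ is an integer, Theorem 2(i) applies to $H_\sigma$ with $q=\lambda/\sigma$, for every real $\sigma<\lambda$ close to $\lambda$. It gives
$$\log J_\lambda(|f|^{2\lambda/\sigma})\le\frac\lambda\sigma\log J_\sigma(|f|^2).$$
Both sides vanish at $\sigma=\lambda$. Comparing their derivatives there gives
$$-\frac1\lambda J_\lambda(|f|^2\log|f|^2)\ge\frac{c'_\lambda}{c_\lambda}+J_\lambda(|f|^2\log h).$$
This is the required inequality.

**General $f$.** We may assume that the entropy is finite. Let $f_k$ be the orthogonal projection onto $H_\lambda$ of $f\mathbf 1_{\{t_1\le1-1/k\}}\in L^2(\nu_\lambda)$. Each $f_k$ is bounded, by (6). Also $\|f_k\|_\lambda\le1$, and $f_k\to f$ in $H_\lambda$ and pointwise. With $u_k=|f_k|^2h^\lambda$,
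$$\sqrt{u_k(z)}\le v(z):=c_\lambda\int\frac{h(z)^{\lambda/2}h(w)^{\lambda/2}}{|h(z,w)|^\lambda}\sqrt{u(w)}\,d\mu(w).$$

The operator $\sqrt u\mapsto v$ is a multiple of convolution on $G$ with $g\mapsto h(g(0))^{\lambda/2}$. This function lies in $L^{p_0}(G)$ for some $1<p_0<2$, because $\lambda>r+n-1$. The Kunze–Stein theorem [C] states that, on a connected semisimple group with finite center, convolution with such a function is bounded on $L^p$ for $p_0<p<p_0'$.

Choose $p_0<p_1<2<p_2<p_0'$. Splitting $\sqrt u$ at height $x$ gives
$$\mu\{v>x\}\le Cx^{-p_1}\int_{\sqrt u>x}u^{p_1/2}d\mu+Cx^{-p_2}\int_{\sqrt u\le x}u^{p_2/2}d\mu.$$
Let $\Psi(x)=x^2\log(e+1/x)$, which is increasing. Integrating the last inequality against $\Psi'(x)\,dx$ gives
$$\int\Psi(v)\,d\mu\le C\int\Psi(\sqrt u)\,d\mu<\infty.$$

Since $0\le-u_k\log u_k\le2\Psi(v)$, dominated convergence shows that the entropy of $f_k/\|f_k\|_\lambda$ tends to that of $f$. The bounded case now gives Theorem 3, and with it Theorem 1. ∎
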